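\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[all]{xy}

\def\BP{\mathbb{P}}
\def\BZ{\mathbb{Z}}
\def\cO{\mathscr{O}}
\def\cS{\mathscr{S}}
\def\cX{\mathscr{X}}
\def\cY{\mathscr{Y}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\sD{\mathsf{D}}
\def\sK{\mathsf{K}}
\def\sP{\mathsf{P}}
\def\sQ{\mathsf{Q}}
\def\sT{\mathsf{T}}
\def\Db{\sD^{\operatorname{b}}}
\def\coh{\operatorname{coh}}
\def\cone{\operatorname{cone}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\H{\operatorname{H}}
\def\Hom{\operatorname{Hom}}
\def\Ker{\operatorname{Ker}}
\def\Mat{\operatorname{M}}
\def\OSpec{\operatorname{OSpec}}
\def\pr{\operatorname{pr}}
\def\RG{\operatorname{R}\!\Gamma}
\def\Spec{\operatorname{Spec}}
\newcommand{\gen}[2]{\langle #1 \rangle_{#2}}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}

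\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Notation}[Lemma]{Notation}

\begin{document}

\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title[Orlov spectra without gaps]
{On the absence of gaps in the Orlov spectra of projective varieties,
and the relation to arcs in the infinity-gon}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\setcounter{section}{-1}
\section{Introduction}
\label{sec:introduction}

This paper is about the Orlov spectrum of the bounded derived category
of a variety $X$.  We show that the spectrum has no gaps when $X$ is
normal and projective, which answers a question of Orlov for these
varieties.  The method is to handle iterated extensions, which can be
pictured as configurations of arcs in the $\infty$-gon.

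If $G$ is an object of a triangulated category $\sT$, then $\gen{G}{n}$
consists of the direct summands of the objects which can be built from
$n$ layers, each a finite direct sum of suspensions of $G$.  The
generation time of $G$ is the least $t$ with $\sT = \gen{G}{t+1}$.
The set of finite generation times is the Orlov spectrum $\OSpec \sT$,
and its least element is the Rouquier dimension $\dim \sT$; see
\cite{BVdB}, \cite{Orlov}, and \cite{Rouquier}.  We write $\OSpec X$
for the spectrum of $\Db(\coh X)$.

Orlov asked in \cite[question 13]{Orlov} whether $\OSpec X$ is an
interval of integers when $X$ is a quasi-projective scheme, smooth or
not.  Ballard, Favero, and Katzarkov called the missing integers gaps.
They found gaps in the spectra of singularity categories, and proposed
in \cite{BFK} to use gaps in $\OSpec X$ as obstructions to
rationality.  For normal projective varieties the answer to Orlov's
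question is as follows.

{\bf Theorem A. }
{\em
Let $X$ be a normal projective variety over an algebraically closed
field of characteristic zero.  Then $\OSpec X$ is an interval of
integers.
}

For a point, the projective line, and an elliptic curve, the spectra
are known to be $\{0\}$, $\{1,2\}$, and $\{1,2,3,4\}$; see
\cite[prop.\ 15]{Orlov} and \cite[thm.\ 1.22]{BFK}.  All other cases
are covered by the next result, which holds in any characteristic and
also applies to some schemes which are not proper.

{\bf Theorem B. }
{\em
Let $X$ be projective over an affine scheme of finite type over an
algebraically closed field.  Suppose that the smooth locus of $X$
contains a smooth connected projective curve of genus at least $2$.
Then
\[
  \OSpec X = \{\, r, r+1, r+2, \ldots \,\}
\]
where $r = \dim \Db(\coh X)$.
}

Nothing is assumed about the canonical class or about semi-orthogonal
decompositions, so the theorem includes K3 surfaces, abelian varieties
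of dimension at least $2$, and Calabi-Yau threefolds.  The
singularities of $X$ away from the curve are arbitrary.

The reason for the absence of gaps is not geometric.  A single
generator with a large generation time forces the existence of
generators with all sufficiently small generation times.  The simplest
form of this principle is our third theorem.

{\bf Theorem C. }
{\em
Let $\sT$ be a triangulated category, linear over a field, in which
$\bigoplus_i \Hom(Y,\Sigma^i Y')$ is finite dimensional for all $Y$
and $Y'$.  If $u$ is in $\OSpec \sT$, then so is each integer $t$ with
\[
  \dim \sT \leq t \leq \sqrt{u}.
\]
In particular, if $\OSpec \sT$ is infinite then it has no gaps.
}

We prove Theorem C over a noetherian graded ring of scalars, and in
that generality the bound $\sqrt{u}$ is sharp; see Example
\ref{exa:sharp}.

The proof has parallels in the work of Holm and J\o rgensen \cite{HJ} on the
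cluster category of type $A_{\infty}$.  They represent its
indecomposable objects by arcs between integers, an arc recording an
interval of composition factors.  Extensions correspond to crossings,
and the arcs in a `fountain', which all start in one integer, are
linked by morphisms with non-zero composition; see \cite[lems.\ 2.5
and 3.6]{HJ}.  We do not apply their theorems, but similar
configurations occur twice below, and the chain in the second case is
modelled on their fountains.

First, an object $G$ with $n$ layers can be drawn as an arc of length
$n$, and its filtration $G_1 \rightarrow G_2 \rightarrow \cdots
\rightarrow G$ as a fountain.  An extension of $m$ copies of $G$ is a
row of $m$ such arcs.  If $m < n$, then the same stretch of the number
line is covered by $m+1$ arcs of length at most $n-1$.  This is the
case $m = 2$, $n = 3$.
\begin{equation}
\label{equ:sketch}
\vcenter{
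  \xymatrix @C=2.2pc {
      0 \ar@{-}[r] \ar@/^2pc/@{-}[rrr]^{G} \ar@/_1.5pc/@{-}[rr]_{G_2}
    & 1 \ar@{-}[r]
    & 2 \ar@{-}[r] \ar@/_1.5pc/@{-}[rr]_{W_1}
    & 3 \ar@{-}[r] \ar@/^2pc/@{-}[rrr]^{G}
    & 4 \ar@{-}[r] \ar@/_1.5pc/@{-}[rr]_{G/G_1}
    & 5 \ar@{-}[r]
    & 6
  }
}
\end{equation}
The difficulty is the arc $W_1$ which crosses the old arcs.  It
depends on the extension, whereas a generator has to be a single
object.  Lemma \ref{lem:move} shows that finitely many crossing arcs
serve for all extensions at once.  Hence a generator can be shortened
by one layer while its generation time grows by at most one, and this
gives an intermediate value theorem.

Secondly, the argument needs some generator with a large generation
time to start from.  In the fountain of arcs $(0,2), (0,3), \ldots$,
the short arc $(j-1,j+1)$ crosses $(0,j)$ and no other arc, for each
$j \geq 2$.  We construct a chain of homological functors and a
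generator whose summands meet the chain in this pattern.

The results can be put in context as follows.

(1) Theorem A proves the bound on gaps predicted in \cite[conj.\
1.11]{BFK} for all smooth projective varieties.  It also shows that
gaps in $\OSpec X$ cannot detect irrationality.

(2) Theorem C applies to each admissible subcategory of the derived
category of a smooth projective variety, and to the derived category
of each finite dimensional algebra of finite global dimension.  Such a
category can only have a gap if its spectrum is finite.

(3) We do not compute the number $r$ in Theorem B.  For a smooth
variety it lies between $\dim X$ and $2 \dim X$ by \cite{Rouquier},
and it is $\dim X$ according to \cite[conj.\ 10]{Orlov}.  We also
leave Orlov's question open for general quasi-projective schemes, in
particular for affine ones.

The closest earlier work we have found is \cite{BFK}, where theorem
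1.10 bounds the jumps in generation time along certain sequences of
mutations, and where theorem 1.9 computes the spectra of the
singularities of type $A$.  The latter computation suggested the form
of Theorem C.  Gaps were studied further in \cite{KK}, and arcs were
used in \cite{Murphy} to bound the spectra of completed discrete
cluster categories.  Several devices below are classical.  The matrix
manipulation in Lemma \ref{lem:move} is a relative of Higman's
linearisation \cite{Higman}, and Lemma \ref{lem:Banach} is an argument
of Banach \cite{Banach}.  Section \ref{sec:slow} encodes a line bundle
by matrices as in \cite{Beauville}, and inverts matrices in the manner
of universal localisation \cite{Schofield}.

Here is the plan.  Section \ref{sec:basic} collects facts on
generation time.  Section \ref{sec:arcs} justifies the sketch
\eqref{equ:sketch} and derives the intermediate value theorem.
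Sections \ref{sec:flags} and \ref{sec:slow} supply the slow generators
which it takes as input.  Theorems A and B are proved in Section
\ref{sec:varieties} and Theorem C in Section \ref{sec:abstract}.  Some
open problems are listed in Section \ref{sec:questions}.

\begin{Notation}
The suspension functor is $\Sigma$, and $\Hom^*(Y,Y')$ stands for
$\bigoplus_i \Hom(Y,\Sigma^i Y')$.  Classes of objects are closed
under isomorphism.  References to \cite{BFK}, \cite{HJ}, and
\cite{Orlov} use the numbering of the arXiv versions.
\end{Notation}

\section{Basic properties of generation time}
\label{sec:basic}

This section fixes terminology.  Throughout, $\sT$ is a triangulated
category.

\begin{Definition}
If $\cX$ and $\cY$ are classes of objects, then $\cX * \cY$ consists
of the objects $E$ which sit in a distinguished triangle $Y
\rightarrow E \rightarrow Y' \rightarrow \Sigma Y$ with $Y \in \cX$
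and $Y' \in \cY$.  This operation is associative.

Let $\cS(G)$ be the class of finite direct sums of objects $\Sigma^i
G$, and let $\gen{G}{n}$ be the class of direct summands of objects of
$\cS(G)^{*n}$, with $\gen{G}{0} = 0$.  The object $G$ is a {\em
classical generator} if $\sT = \bigcup_n \gen{G}{n}$, and a {\em
strong generator} if $\sT = \gen{G}{n}$ for some $n$.
\end{Definition}

\begin{Remark}
[Counting layers]
\label{rmk:rules}
By \cite[sec.\ 2.2]{BVdB}, the definition agrees with the one in
\cite{Orlov}.  The classes $\gen{G}{n}$ increase with $n$ and are
closed under suspensions, finite sums, and summands.  We have
\[
  \gen{G}{m} * \gen{G}{n} \subseteq \gen{G}{m+n},
  \qquad
  G \in \gen{B}{n} \; \Rightarrow \; \gen{G}{m} \subseteq \gen{B}{mn},
\]
and a triangulated functor $F$ sends $\gen{G}{n}$ into $\gen{FG}{n}$.
\end{Remark}

The following is the well known ghost lemma; cf.\ \cite{Rouquier}.

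\begin{Lemma}
\label{lem:ghost}
Let $H_n \rightarrow H_{n-1} \rightarrow \cdots \rightarrow H_1$ be
natural transformations of homological functors on $\sT$.  If each of
them vanishes on all the objects $\Sigma^i B$, then their composition
vanishes on $\gen{B}{n-1}$.
\end{Lemma}

\begin{proof}
Let $Y \rightarrow E \rightarrow Y'$ be part of a distinguished
triangle, and let $H \rightarrow H' \rightarrow H''$ be natural
transformations of homological functors, the first vanishing on $Y'$
and the second on $Y$.  The image of $H(E)$ in $H'(E)$ goes to zero in
$H'(Y')$.  So it comes from $H'(Y)$ and goes to zero in $H''(E)$.  Now
use induction on $n$ and pass to summands.
\end{proof}

\begin{Setup}
\label{set:scalars}
Let $R$ be a commutative noetherian graded ring, concentrated in even
degrees, which acts centrally on $\sT$.  That is, each element of
$R^i$ gives a natural transformation $\operatorname{id} \rightarrow
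\Sigma^i$ commuting with $\Sigma$, compatibly with the ring structure.
Then each $\Hom^*(Y,Y')$ is a graded $R$-module.  For Theorems A, B,
and C it is enough to let $R$ be an ordinary ring over which $\sT$ is
linear.

An object $A$ is called {\em finite} if $\Hom^*(A,Y)$ is finitely
generated over $R$ for each $Y$ in $\sT$.
\end{Setup}

\begin{Remark}
[Scalar matrices]
\label{rmk:scalar}
For a finite family $I = (q_{\mu})$ of integers, write $Y^I =
\bigoplus_{\mu} \Sigma^{q_{\mu}} Y$.  This is a functor of $Y$, and
$\cone(f^I) \cong \cone(f)^I$.  We often abbreviate $f^I$ to $f$.

A matrix with homogeneous entries from $R$ of the appropriate degrees
gives a morphism $\theta : Y^I \rightarrow Y^J$ for each $Y$.  We call
$\theta$ a {\em scalar matrix}.  It is natural in $Y$.
\end{Remark}

\section{Moving the arcs}
\label{sec:arcs}

This section contains the main argument of the paper.  We work in
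Setup \ref{set:scalars}.

\begin{Lemma}
\label{lem:move}
Let $G_1 \rightarrow G_2 \rightarrow \cdots \rightarrow G_m
\rightarrow G$ be morphisms in $\sT$ where $m \geq 1$ and the objects
$G_j$ are finite.  Complete the compositions $\iota_j : G_j
\rightarrow G$ to distinguished triangles
\[
  G_j \stackrel{\iota_j}{\longrightarrow} G
  \stackrel{\pi_j}{\longrightarrow} G/G_j \longrightarrow \Sigma G_j.
\]
There are objects $W_j \in (G/G_{j+1}) * \cS(G_j)$ for $1 \leq j \leq
m-1$ such that
\[
  G' = \bigoplus_{j=1}^{m} \big( G_j \oplus G/G_j \big)
       \oplus \bigoplus_{j=1}^{m-1} W_j
\]
satisfies $\gen{G}{m} \subseteq \gen{G'}{m+1}$.
\end{Lemma}

\begin{proof}
For $1 \leq j \leq m-1$, consider the $R$-linear map
\[
  \Hom^*(G,G) \rightarrow \Hom^*(G_j,G/G_{j+1}),
  \qquad
  f \mapsto \pi_{j+1} f \iota_j.
\]
Its image is finitely generated since $G_j$ is finite and $R$ is
noetherian.  So there is a morphism $e : G^E \rightarrow G$, with $E$
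a finite family, whose components are sent to generators of the image
for every $j$.  Set
\[
  w_j = \pi_{j+1} e \iota_j : G_j^E \rightarrow G/G_{j+1},
  \qquad
  W_j = \cone(w_j).
\]
Then $W_j$ is in $(G/G_{j+1}) * \cS(G_j)$.  We will use two facts.

(a)  For each morphism $f : G^I \rightarrow G^J$ there is a scalar
matrix $\theta : G^I \rightarrow (G^E)^J$ such that $\pi_{j+1} (f -
e^J \theta) \iota_j = 0$.  This follows from the choice of $e$, one
component of $f$ at a time.

(b)  Each scalar matrix $\theta$ satisfies $\pi_{j+1} \theta \iota_j =
0$.  This is because $\theta$ commutes with $\iota_j$, which factors
through $\iota_{j+1}$.

We prove the following by induction on $j = 1, \ldots, m$.
\begin{equation}
\label{equ:claim}
  \begin{array}{l}
    \mbox{For each $Y \in \cS(G)^{*j}$ there is a morphism
          $v : G^J \rightarrow Y$} \\
    \mbox{such that $\cone(v \iota_j)$ is in $\gen{G'}{j}$.}
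  \end{array}
\end{equation}
The case $j = m$ gives $Y \in \cS(G_m) * \gen{G'}{m} \subseteq
\gen{G'}{m+1}$, and the lemma follows by passing to summands.

If $j = 1$ then $Y$ has the form $G^J$ and we can let $v$ be the
identity, since $\cone(\iota_1^J) \cong (G/G_1)^J$.

Suppose that \eqref{equ:claim} holds for some $j < m$ and let $Y$ be
in $\cS(G)^{*(j+1)}$.  There is a distinguished triangle
\[
  Z \stackrel{\delta}{\longrightarrow} G^J
  \stackrel{v}{\longrightarrow} Y \longrightarrow \Sigma Z
\]
with $Z \in \cS(G)^{*j}$.  By induction there is a morphism $g : G^I
\rightarrow Z$ with $\cone(g \iota_j) \in \gen{G'}{j}$.  Write
$(G^E)^J = G^{J'}$ and abbreviate $e^J$ to $e$.  By (a) there is a
scalar matrix $\theta : G^I \rightarrow G^{J'}$ such that
\begin{equation}
\label{equ:theta}
  \pi_{j+1} (\delta g - e \theta) \iota_j = 0.
\end{equation}
Consider the morphisms
\[
  G^I \oplus G^{J'}
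  \stackrel{g'}{\longrightarrow} Z \oplus G^{J'}
  \stackrel{\delta'}{\longrightarrow} G^J \oplus G^{J'}
  \stackrel{v'}{\longrightarrow} Y
\]
given by
\[
  g' = \begin{pmatrix} g & 0 \\ \theta & 1 \end{pmatrix},
  \qquad
  \delta' = \begin{pmatrix} \delta & -e \\ 0 & 1 \end{pmatrix},
  \qquad
  v' = \begin{pmatrix} v & ve \end{pmatrix}.
\]
We will show that $v'$ has the property required in \eqref{equ:claim}
for $j+1$.

The morphisms $\delta'$ and $v'$ are consecutive in a distinguished
triangle.  Namely, they arise from $\delta \oplus 1$ and $(v \;\; 0)$
through the automorphism $\left( \begin{smallmatrix} 1 & -e \\ 0 & 1
\end{smallmatrix} \right)$ of $G^J \oplus G^{J'}$.  Set
\[
  \alpha = g' \iota_j, \qquad \beta = \pi_{j+1} \delta'.
\]
The octahedral axiom for the composition $v' \iota_{j+1}$ gives
$\cone(v' \iota_{j+1}) \cong \cone(\beta)$, and the octahedral axiom
for $\beta \alpha$ gives
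\begin{equation}
\label{equ:octahedron}
  \cone(\beta) \in \cone(\beta \alpha) * \Sigma \cone(\alpha).
\end{equation}

Since $\theta$ is natural, we have
\[
  \alpha =
  \begin{pmatrix} g \iota_j & 0 \\ 0 & \iota_j \end{pmatrix}
  \begin{pmatrix} 1 & 0 \\ \theta & 1 \end{pmatrix}
\]
where the second factor is an automorphism of $G_j^I \oplus G_j^{J'}$.
Hence
\[
  \cone(\alpha) \cong \cone(g \iota_j) \oplus (G/G_j)^{J'}
  \in \gen{G'}{j}.
\]
On the other hand, \eqref{equ:theta} and (b) give
\[
  \beta \alpha
  = \pi_{j+1}
    \begin{pmatrix} \delta g - e \theta & -e \\ \theta & 1 \end{pmatrix}
    \iota_j
  = \begin{pmatrix} 0 & -w_j^J \\ 0 & 0 \end{pmatrix}.
\]
Hence
\[
  \cone(\beta \alpha)
  \cong \Sigma G_j^I \oplus W_j^J \oplus (G/G_{j+1})^{J'}
  \in \gen{G'}{1}.
\]
Now \eqref{equ:octahedron} shows that $\cone(v' \iota_{j+1})$ is in
$\gen{G'}{j+1}$.
\end{proof}

For Theorem C we will measure the length of an arc in $\sT$ itself.
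For a singular scheme, where some objects may fail to be finite, we
will measure it on the smooth locus.  The following covers both cases.

\begin{Setup}
\label{set:functor}
Suppose that $\sT$ has a strong generator.  Let $F : \sT \rightarrow
\sD$ be an essentially surjective triangulated functor, and let $\sP$
be a full triangulated subcategory of $\sT$ which consists of finite
objects and has this lifting property.
\begin{itemize}
  \item[(L)]  Given $A \in \sP$, $Y \in \sT$, and $f : FA \rightarrow
  FY$, there are an object $A' \in \sP$, a morphism $f' : A'
  \rightarrow Y$, and an isomorphism $s : FA' \rightarrow FA$ such
  that $Ff' = fs$.
\end{itemize}
Let $B$ be a classical generator of $\sD$ which lies in the essential
image $F\sP$.
\end{Setup}

\begin{Lemma}
\label{lem:shorten}
In Setup \ref{set:functor}, suppose that $\sT = \gen{G}{m}$ and $FG
\in \gen{B}{n}$ with $1 \leq m < n$.  Then there is an object $G'$
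with
\[
  \sT = \gen{G'}{m+1}, \qquad FG' \in \gen{B}{n-1}.
\]
\end{Lemma}

\begin{proof}
Since $F$ is essentially surjective, we can add a summand to $G$ and
assume $FG \in \cS(B)^{*n}$.  There are then morphisms
\[
  0 = \overline{G}_0 \rightarrow \overline{G}_1 \rightarrow \cdots
  \rightarrow \overline{G}_n = FG
\]
with cones in $\cS(B)$.  So $\overline{G}_j$ is in $\cS(B)^{*j}$, and
the cone of $\overline{G}_j \rightarrow FG$ is in $\cS(B)^{*(n-j)}$ by
the octahedral axiom.

Property (L) implies that $F\sP$ is closed under cones.  It is closed
under suspensions and finite sums and contains $B$, so it contains
each $\overline{G}_j$.  Using (L) for $j = m, m-1, \ldots, 1$ in turn,
we get morphisms
\[
  G_1 \rightarrow \cdots \rightarrow G_m \rightarrow G
\]
with $G_j \in \sP$ whose image under $F$ is isomorphic to
$\overline{G}_1 \rightarrow \cdots \rightarrow \overline{G}_m
\rightarrow FG$.

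Lemma \ref{lem:move} now provides $G'$ with $\sT = \gen{G'}{m+1}$.
The images of its summands satisfy
\[
  FG_j \in \gen{B}{j}, \qquad
  F(G/G_j) \in \gen{B}{n-j}, \qquad
  FW_j \in \gen{B}{n-j-1} * \gen{B}{j}.
\]
Since $1 \leq j \leq m \leq n-1$, they are all in $\gen{B}{n-1}$.
\end{proof}

This leads to the intermediate value theorem.

\begin{Proposition}
\label{pro:intermediate}
In Setup \ref{set:functor}, suppose that $\sD \neq \gen{B}{u}$ for an
integer $u \geq 0$.  Then each integer $t$ with $\dim \sT \leq t \leq
\sqrt{u}$ is in $\OSpec \sT$.
\end{Proposition}

\begin{proof}
For $n \geq 1$, let $m(n)$ be the least $m$ such that $\sT =
\gen{G}{m}$ for some $G$ with $FG \in \gen{B}{n}$.  Set $m(n) =
\infty$ if there is no such $m$.  We have $m(n) \geq 1$ since $\sT$ is
non-zero.  If $m(n)$ is finite, then Remark \ref{rmk:rules} gives $\sD
= \gen{B}{n \cdot m(n)}$ whence
\begin{equation}
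\label{equ:product}
  n \cdot m(n) > u.
\end{equation}
Since $B$ is a classical generator, we have $m(n) = \dim \sT + 1 \leq
t+1$ for large $n$.  So there is a least $n \geq 1$ with $m(n) \leq
t+1$.

Suppose that $m(n) \leq t$.  Then \eqref{equ:product} gives $nt > u
\geq t^2$, so $n > t \geq m(n) \geq 1$.  Lemma \ref{lem:shorten}
applies and gives $m(n-1) \leq m(n) + 1 \leq t+1$, contradicting the
choice of $n$.

Hence $m(n) = t+1$.  An object $G$ which attains this minimum has $\sT
= \gen{G}{t+1}$ and $\sT \neq \gen{G}{t}$, so its generation time is
$t$.
\end{proof}

\section{A fountain of vector spaces}
\label{sec:flags}

This section is linear algebra.  It constructs the crossing pattern
which will be transferred to a derived category in Section
\ref{sec:slow}.  We fix a field $k$ and an integer $n \geq 2$.

\begin{Definition}
A {\em flag} $N$ is a chain of vector spaces $N(1) \supseteq \cdots
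\supseteq N(n)$.  A morphism of flags is a linear map between the
first terms which respects the chains.  Direct sums are formed
termwise.

Set $N(n+1) = 0$.  Up to isomorphism, $N$ is determined by the
dimensions of the spaces $N(i)/N(i+1)$.  For $0 \leq j \leq n$, let
$Q_j$ be the flag for which this dimension is countably infinite when
$i \leq j$ and zero when $i > j$.  In particular $Q_0 = 0$.  Write $Q
= Q_n$.
\end{Definition}

The inclusions $Q(n) \subseteq \cdots \subseteq Q(1)$ play the part of
the fountain.  Part (ii) of the next lemma says that the $j$th of a
list of operators can only `cross' the $j$th term.

\begin{Lemma}
\label{lem:operators}
There are endomorphisms $x_1, \ldots, x_n, y_1, \ldots, y_n, z$ of $Q$
with the following properties, where $y_0 = 1$ and $1 \leq i,j \leq n$.
\begin{enumerate}

  \item[(i)]  $y_j x_j$ is bijective on $Q(i)$ for all $i$ and $j$.

\smallskip

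  \item[(ii)]  $y_{j-1} x_j$ is bijective on $Q(i)$ when $i \neq j$.

\smallskip

  \item[(iii)]  $\left( \begin{smallmatrix} y_n \\ z \end{smallmatrix}
  \right) : Q(i) \rightarrow Q(i) \oplus Q(i)$ is bijective for all
  $i$.

\end{enumerate}
\end{Lemma}

\begin{proof}
For $1 \leq j \leq n$ there is a morphism $c_j : Q_{j-1} \rightarrow
Q_j$ which is bijective on the $i$th terms for $i \neq j$.  For $j =
1$ it is zero.  For $j \geq 2$, take spaces $\Omega_l$ of countably
infinite dimension and write
\[
  Q_{j-1}(i) = \bigoplus_{i \leq l \leq j-1} \Omega_l,
  \qquad
  Q_j(i) = \bigoplus_{i \leq l \leq j} \Omega_l.
\]
Let $c_j$ be the identity on $\Omega_l$ for $l \leq j-2$, and let it
map $\Omega_{j-1}$ isomorphically to $\Omega_{j-1} \oplus \Omega_j$.

Choose a decomposition $Q = Q' \oplus Q_1 \oplus \cdots \oplus Q_n$
with $Q' \cong Q$.  Denote the projections by $\pr_j : Q \rightarrow
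Q_j$, with $\pr_0 = 0$, and set
\[
  p_j = \pr_j + c_j \pr_{j-1} : Q \rightarrow Q_j.
\]
This is the identity on $Q_j$, so it is a split epimorphism and $\Ker
p_j \cong Q/Q_j \cong Q$.  Let $x_j$ map $Q$ isomorphically onto $\Ker
p_j$, and let $y_j$ be the composition $Q \rightarrow Q/Q_j \cong Q$.

On $Q(i)$, the map $x_j$ is injective and the map $y_l$ is surjective
with kernel $Q_l(i)$, also for $l = 0$.  So $y_l x_j$ is bijective on
$Q(i)$ precisely if $Q_l(i)$ is a complement to the kernel of $p_j$,
that is, if $p_j : Q_l(i) \rightarrow Q_j(i)$ is bijective.  This map
is the identity for $l = j$ and it is $c_j$ for $l = j-1$, proving (i)
and (ii).  Part (iii) holds with $z = \pr_n$.
\end{proof}

The next lemma reduces the number of operators to two.  It allows us
to treat curves of genus $2$.

\begin{Lemma}
\label{lem:Banach}
Given endomorphisms $f_1, \ldots, f_l$ of $Q$, there are endomorphisms
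$a_1$ and $a_2$ of $Q$ such that $f_i = a_2^2 a_1^i a_2 a_1$ for $1
\leq i \leq l$.
\end{Lemma}

\begin{proof}
Write $Q = \bigoplus_{i \geq 0} Q^i$ and $Q^0 = \bigoplus_{i \geq 1}
Q^{0,i}$ with all the summands isomorphic to $Q$.  Let $a_1$ map each
$Q^i$ isomorphically to $Q^{i+1}$.  For $i \geq 1$, let $a_2$ map
$Q^i$ isomorphically to $Q^{0,i}$.  Then $a_2 a_1$ is an isomorphism
from $Q$ to $Q^0$, so $b_i = a_2 a_1^i a_2 a_1$ is an isomorphism from
$Q$ to $Q^{0,i}$.  We have not yet defined $a_2$ on $Q^0$.  Let it be
$f_i b_i^{-1}$ on $Q^{0,i}$ for $i \leq l$, and zero for $i > l$.
\end{proof}

\section{Slow generators}
\label{sec:slow}

This technical section produces the objects $B$ to which Proposition
\ref{pro:intermediate} will be applied.

\begin{Setup}
\label{set:curve}
Let $k$ be algebraically closed and let $U$ be a smooth locally closed
subscheme of a projective space over $k$.  Let $C \subseteq U$ be a
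smooth connected projective curve of genus $g \geq 2$ and degree $h$.
We write $\sD = \Db(\coh U)$ and identify it with the bounded derived
category of vector bundles on $U$.  Set $P = \cO_U(1)$.

Pick a line bundle $L$ on $C$ of degree $g-1$ outside the theta
divisor, so $\H^0(L) = \H^1(L) = 0$.  Consider the thick subcategory
\[
  \sK = \{\, Y \in \sD \,|\, \RG(C, Y|_C \otimes L) = 0 \,\},
\]
which contains $\cO_U$.  Let $\sQ = \sD/\sK$ be the Verdier quotient
and set $\Lambda = \End_{\sQ}(P)$.
\end{Setup}

We will use repeatedly that homological functors on $\sD$ which vanish
on $\sK$ descend to $\sQ$, as do natural transformations between them.
The value of such a functor at $P$ is a $\Lambda$-module.

\begin{Lemma}
\label{lem:pencil}
For each $j \geq 1$ there is a morphism $\mu_j : P^{\oplus j}
\rightarrow \cO_U(j)$ which becomes invertible in $\sQ$.
\end{Lemma}

\begin{proof}
Pick linear forms $s_0$ and $s_1$ without a common zero on $C$, and
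let the components of $\mu_j$ be the monomials of degree $j-1$ in
$s_0$ and $s_1$.  The restriction of $\mu_j$ to $C$ is the pullback
along $(s_0 : s_1) : C \rightarrow \BP^1$ of the surjection in the
exact sequence
\[
  0 \rightarrow \cO_{\BP^1}^{\oplus (j-1)}
  \rightarrow \cO_{\BP^1}(1)^{\oplus j}
  \rightarrow \cO_{\BP^1}(j) \rightarrow 0.
\]
So $\cone(\mu_j)|_C \cong \Sigma \cO_C^{\oplus (j-1)}$, whence
$\cone(\mu_j)$ is in $\sK$.
\end{proof}

Let $M$ be a vector bundle on $C$ which is an iterated extension of
copies of $L$.  The functor $\RG(C, (-)|_C \otimes M)$ vanishes on
$\sK$, so
\[
  V_M = \H^0(M(1))
\]
is a $\Lambda$-module.  We have $\H^1(L(1)) = 0$, so $M \mapsto V_M$
is exact and $V = V_L$ has dimension $h$.

\begin{Lemma}
\label{lem:simple}
\begin{enumerate}

  \item[(i)]  The $\Lambda$-module $V$ is simple.

\smallskip

  \item[(ii)]  If $0 \rightarrow L \rightarrow M \rightarrow L
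  \rightarrow 0$ is a non-split extension, then the sequence of
  $\Lambda$-modules $0 \rightarrow V \rightarrow V_M \rightarrow V
  \rightarrow 0$ is non-split.

\end{enumerate}
\end{Lemma}

\begin{proof}
Let $S$ be the homogeneous coordinate ring of the ambient projective
space, and consider the graded $S$-module $\Gamma_M = \bigoplus_{j
\geq 1} \H^0(M(j))$.  By Lemma \ref{lem:pencil}, its component of
degree $j$ is naturally identified with $V_M^{\oplus j}$.  A linear
form $s$ acts on this component by $\mu_{j+1}^{-1} s \mu_j$, which is
a matrix over $\Lambda$ independent of $M$.  So $\Lambda$-submodules
of $V_M$ give graded submodules of $\Gamma_M$, and $\Lambda$-linear
maps $V_M \rightarrow V_{M'}$ give $S$-linear maps $\Gamma_M
\rightarrow \Gamma_{M'}$.

(i).  Let $V' \subseteq V$ be a submodule containing an element
$\sigma \neq 0$.  The corresponding submodule of $\Gamma_L$ has
dimension $j \dim V'$ in degree $j$.  It contains $S \sigma$, which is
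a shifted copy of the homogeneous coordinate ring of $C$ and has
dimension $h(j-1) + 1 - g$ in large degrees $j$.  Hence $\dim V' \geq
h$ and $V' = V$.

(ii).  A section of $V_M \rightarrow V$ gives a section of $\Gamma_M
\rightarrow \Gamma_L$, and sheafification gives a section of $M
\rightarrow L$.
\end{proof}

\begin{Remark}
[A first order deformation]
\label{rmk:first_order}
Cover $C$ by two affine open sets $C_0$ and $C_1$.  Since $g \geq 2$,
there are regular functions $\xi_1$ and $\xi_2$ on $C_0 \cap C_1$
whose classes in $\H^1(\cO_C)$ are linearly independent.  For a vector
bundle $Y$ on $U$, set
\begin{align*}
  \check{C}^0(Y) & = \Gamma(C_0, Y|_C \otimes L)
                     \oplus \Gamma(C_1, Y|_C \otimes L), \\
  \check{C}^1(Y) & = \Gamma(C_0 \cap C_1, Y|_C \otimes L).
\end{align*}
These are exact functors of $Y$.  There are natural maps $\partial,
\eta_1, \eta_2 : \check{C}^0(Y) \rightarrow \check{C}^1(Y)$ given by
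$\partial(\sigma_0,\sigma_1) = \sigma_0 - \sigma_1$ and
$\eta_i(\sigma_0,\sigma_1) = \xi_i \sigma_0$.

Let $A = k[\varepsilon_1,\varepsilon_2] /
(\varepsilon_1,\varepsilon_2)^2$ with maximal ideal $\fm$.  Glue two
copies of $L \otimes_k A$ by the transition function $1 + \xi_1
\varepsilon_1 + \xi_2 \varepsilon_2$.  The result $L_A$ is an iterated
extension of copies of $L$, and the cohomology of $Y|_C \otimes L_A$
is computed by the complex
\[
  \Phi_A(Y) = \Big( \check{C}^0(Y) \otimes A
  \xrightarrow{\; \partial + \eta_1 \varepsilon_1 + \eta_2 \varepsilon_2 \;}
  \check{C}^1(Y) \otimes A \Big).
\]
For $Y = P$, the map $\partial$ is surjective, so the differential is
a split surjection of free $A$-modules.  Hence $V_A = \H^0 \Phi_A(P)$
is a free $A$-module with $V_A / \fm V_A = V$, and $\Lambda$ acts on
it by $A$-linear maps.
\end{Remark}

\begin{Lemma}
\label{lem:coordinates}
There are $\alpha_1, \alpha_2 \in \Lambda$ which act on $V_A$ as
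multiplication by $\varepsilon_1$ and $\varepsilon_2$.
\end{Lemma}

\begin{proof}
Let $\overline{\Lambda}$ be the image of $\Lambda$ in $\End_A(V_A)
\cong \Mat_h(A)$.  By Lemma \ref{lem:simple}(i) and Burnside's
theorem, it surjects onto $\Mat_h(k)$.  So $\overline{\Lambda} \cap
\Mat_h(\fm)$ is a sub-bimodule of $\Mat_h(\fm) = \Mat_h(k) \otimes
\fm$ over $\Mat_h(k)$, and has the form $\Mat_h(k) \otimes \fn$ for a
subspace $\fn \subseteq \fm$.  It is enough to show $\fn = \fm$.

If not, there is a surjection of algebras $A \rightarrow
k[\varepsilon]/(\varepsilon^2)$ which annihilates $\fn$.  Base change
along it turns $L_A$ into a self-extension $M$ of $L$ and turns $V_A$
into $V_M$.  The class of $M$ in $\Ext^1(L,L) = \H^1(\cO_C)$ is a
non-trivial linear combination of the classes of $\xi_1$ and $\xi_2$,
so it is non-zero.  But $\Lambda$ acts on $V_M$ through the semisimple
algebra $\Mat_h(k)$, and this contradicts Lemma \ref{lem:simple}(ii).
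\end{proof}

\begin{Remark}
[A deformation with operator coefficients]
\label{rmk:operators}
Let $N$ be a vector space with endomorphisms $a_1$ and $a_2$, which
need not commute.  For a vector bundle $Y$ on $U$, define a complex of
$k[[\tau]]$-modules in degrees $0$ and $1$ by
\[
  \Phi_N(Y) = \Big( \big( \check{C}^0(Y) \otimes N \big)[[\tau]]
  \longrightarrow
  \big( \check{C}^1(Y) \otimes N \big)[[\tau]] \Big)
\]
with differential $\partial \otimes 1 + \tau (\eta_1 \otimes a_1 +
\eta_2 \otimes a_2)$.  This is exact in $Y$, so taking total complexes
gives a triangulated functor on $\sD$.  It is natural in $N$ with
respect to maps which commute with $a_1$ and $a_2$.

If $Y$ is in $\sK$, then $\Phi_N(Y)$ is acyclic modulo $\tau$.  Given
a cycle, we can then subtract a boundary and divide by $\tau$ to get a
new cycle.  Repeating this expresses the original cycle as the
boundary of a power series.  So $\Phi_N$ vanishes on $\sK$, and $V_N =
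\H^0 \Phi_N(P)$ is a $\Lambda$-module.
\end{Remark}

\begin{Lemma}
\label{lem:action}
In the situation of Remark \ref{rmk:operators}, the following hold.
\begin{enumerate}

  \item[(i)]  $\Phi_N(P)$ has cohomology only in degree $0$.  The
  $k[[\tau]]$-module $V_N$ is torsion free and $\tau$-adically
  complete, and $V_N / \tau V_N = V \otimes N$ naturally in $N$.

\smallskip

  \item[(ii)]  The element $\alpha_i$ acts on $V_N$ as $\tau
  \widetilde{a}_i$, where $\widetilde{a}_i$ is a $k[[\tau]]$-linear
  map which reduces to $1 \otimes a_i$ modulo $\tau$.

\end{enumerate}
\end{Lemma}

\begin{proof}
(i).  Pick a linear section of the surjection $\partial \otimes 1$.
Its composition with the differential of $\Phi_N(P)$ is the identity
modulo $\tau$, hence invertible.  So the differential is a split
surjection.  Its kernel $V_N$ is therefore a direct summand of $(
\check{C}^0(P) \otimes N )[[\tau]]$, and its formation commutes with
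reduction modulo powers of $\tau$.

(ii).  View $N_2 = N \otimes k[\tau]/(\tau^2)$ as an $A$-module by
letting $\varepsilon_i$ act as $\tau a_i$.  Comparing the
differentials gives
\[
  \Phi_N(Y) / \tau^2 \Phi_N(Y) = \Phi_A(Y) \otimes_A N_2,
\]
naturally in $Y$.  For $Y = P$, the differentials of $\Phi_N(P)$ and
$\Phi_A(P)$ are split surjections, so we get $V_N / \tau^2 V_N = V_A
\otimes_A N_2$.  This identification is $\Lambda$-linear, because the
two surjections
\[
  V_N \rightarrow \H^0 \big( \Phi_A(P) \otimes_A N_2 \big)
  \leftarrow V_A \otimes_k N_2
\]
come from natural transformations of functors which vanish on $\sK$.
By Lemma \ref{lem:coordinates}, the element $\alpha_i$ acts on $V_A
\otimes_A N_2$ as $1 \otimes \tau a_i$.  Since $V_N$ is torsion free,
the claim follows.
\end{proof}

\begin{Proposition}
\label{pro:slow}
In Setup \ref{set:curve}, for each $n \geq 2$ there is a classical
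generator $B$ of $\sD$ such that $P$ is not in $\gen{B}{n-1}$.
\end{Proposition}

\begin{proof}
Take the flag $Q$ and the endomorphisms $x_j$, $y_j$, $z$ of Lemma
\ref{lem:operators}.  By Lemma \ref{lem:Banach}, they are monomials in
two endomorphisms $a_1$ and $a_2$ of $Q$.  Substitute $\alpha_1$ and
$\alpha_2$ for $a_1$ and $a_2$ in these monomials to get elements
$\hat{x}_j$, $\hat{y}_j$, $\hat{z}$ of $\Lambda$, and set $\hat{y}_0 =
1$.  Form the following cones in $\sQ$, which has the same objects as
$\sD$.
\[
  E_0 = \cone \begin{pmatrix} \hat{y}_n \\ \hat{z} \end{pmatrix}
        \oplus \bigoplus_{j=1}^n \cone(\hat{y}_j \hat{x}_j),
  \qquad
  E_j = \cone(\hat{y}_{j-1} \hat{x}_j) \;\mbox{ for }\; 1 \leq j \leq n.
\]

We first construct $B$.  Let $\sD'$ be the Verdier quotient of $\sD$
by the thick subcategory generated by $\sK$ and $E_0, \ldots, E_n$.
The quotient functor factors through $\sQ$, and the morphisms
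\[
  \hat{x}_1, \;\; \hat{y}_1 \hat{x}_1, \;\; \hat{y}_1 \hat{x}_2, \;\;
  \hat{y}_2 \hat{x}_2, \;\; \ldots, \;\; \hat{y}_n \hat{x}_n
\]
are invertible in $\sD'$.  Reading from left to right shows that each
$\hat{x}_j$ and $\hat{y}_j$ is invertible in $\sD'$.  So is $\left(
\begin{smallmatrix} \hat{y}_n \\ \hat{z} \end{smallmatrix} \right)$,
hence so is the first projection $P \oplus P \rightarrow P$.  This
means that $P$ is zero in $\sD'$, and by Lemma \ref{lem:pencil} so is
$\cO_U(j)$ for each $j \geq 1$.

The object $\bigoplus_{j=1}^{\dim U + 1} \cO_U(j)$ is a classical
generator of $\sD$ by \cite[thm.\ 4]{Orlov}.  We have shown that it is
in the thick subcategory generated by $\sK$ and the $E_j$.  Only
finitely many objects of $\sK$ are needed to build it; let $K$ be
their direct sum.  Then
\[
  B = K \oplus E_0 \oplus E_1 \oplus \cdots \oplus E_n
\]
is a classical generator of $\sD$.

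We now show that $B$ is slow.  Each $Q(i)$ is stable under $a_1$ and
$a_2$, so Remark \ref{rmk:operators} gives homological functors
\[
  H_i = \big( \H^0 \Phi_{Q(i)}(-) \big) [\tau^{-1}]
\]
which vanish on $\sK$.  The inclusions in $Q$ give natural
transformations $H_n \rightarrow \cdots \rightarrow H_1$.  By Lemma
\ref{lem:action}(i), the map $V_{Q(n)} \rightarrow V_{Q(1)}$ is
non-zero modulo $\tau$ and its target is torsion free.  So
\begin{equation}
\label{equ:non-zero}
  H_n(P) \rightarrow H_1(P) \; \mbox{ is non-zero.}
\end{equation}

By Lemma \ref{lem:action}(ii), a monomial of length $l$ in $\alpha_1$
and $\alpha_2$ acts on $V_{Q(i)}$ as $\tau^l$ times a map whose
reduction modulo $\tau$ is given by the same monomial in $a_1$ and
$a_2$.  A linear map between complete torsion free $k[[\tau]]$-modules
is bijective if it is bijective modulo $\tau$.  So Lemma
\ref{lem:operators} shows that $H_i$ inverts each $\hat{y}_j
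\hat{x}_j$, and inverts $\hat{y}_{j-1} \hat{x}_j$ when $j \neq i$.  It
also inverts $\left( \begin{smallmatrix} \hat{y}_n \\ \hat{z}
\end{smallmatrix} \right)$, as we see by dividing each row by its own
power of $\tau$.  Since $H_i(\Sigma^p P) = 0$ for $p \neq 0$, it
follows that
\[
  H_i(\Sigma^p E_j) = 0
  \quad \mbox{for all $p$, when $0 \leq j \leq n$ and $j \neq i$.}
\]
This is the crossing pattern described in the Introduction.

For each of the summands $K, E_0, \ldots, E_n$ of $B$, at least one of
$H_{i+1}$ and $H_i$ therefore vanishes on all its suspensions.  So
$H_{i+1} \rightarrow H_i$ vanishes on all the objects $\Sigma^p B$.
By Lemma \ref{lem:ghost} and \eqref{equ:non-zero}, the object $P$ is
not in $\gen{B}{n-1}$.
\end{proof}

\section{The Orlov spectrum of a variety}
\label{sec:varieties}

We can now prove Theorems A and B, which appear below as Theorems
\ref{thm:normal} and \ref{thm:relative}.  The field $k$ is
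algebraically closed.

\begin{Remark}
[Results from the literature]
\label{rmk:literature}
Let $X$ be a quasi-projective scheme over $k$ and let $U$ be an open
subscheme.  We need the following facts.
\begin{enumerate}

  \item[(i)]  The category $\Db(\coh X)$ has a strong generator.  This
  is due to Rouquier \cite{Rouquier}; see also \cite[thm.\ 5]{Orlov}.

\smallskip

  \item[(ii)]  If $B$ is a perfect complex on $U$, then $B \oplus
  \Sigma B$ is isomorphic to the restriction of a perfect complex on
  $X$.

\smallskip

  \item[(iii)]  Let $A$ be a perfect complex on $X$, let $Y$ be a
  complex with quasi-coherent cohomology, and let $f : A|_U
  \rightarrow Y|_U$ be a morphism in the derived category.  Then there
  are a perfect complex $A'$ on $X$ and morphisms $s : A' \rightarrow
  A$ and $f' : A' \rightarrow Y$ such that $s|_U$ is invertible and
  $f'|_U = f \circ s|_U$.

\end{enumerate}
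Parts (ii) and (iii) are the localisation theorem of Thomason and
Trobaugh \cite[sec.\ 5.2]{TT} in the form given by Neeman \cite[thm.\
2.1]{Neeman}.
\end{Remark}

\begin{Theorem}
\label{thm:relative}
Let $R$ be a finitely generated commutative $k$-algebra and let $X$ be
a scheme which is projective over $\Spec R$.  Suppose that the smooth
locus $U$ of $X$ over $k$ contains a smooth connected projective curve
of genus at least $2$.  Then $\OSpec X$ consists of all integers $t
\geq \dim \Db(\coh X)$.
\end{Theorem}

\begin{proof}
We check the conditions of Setup \ref{set:functor} for the restriction
functor
\[
  F : \sT = \Db(\coh X) \rightarrow \sD = \Db(\coh U),
\]
with $\sP$ the perfect complexes on $X$ and $R$ placed in degree $0$.

The category $\sT$ has a strong generator by Remark
\ref{rmk:literature}(i).  The functor $F$ is essentially surjective
because a bounded complex of coherent sheaves on $U$ extends to such a
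complex on $X$.  If $A$ is in $\sP$ and $Y$ is in $\sT$, then
$\Hom^*(A,Y)$ is the hypercohomology of the bounded coherent complex
$A^{\vee} \otimes^{\operatorname{L}} Y$.  It is finitely generated
over $R$ since $X$ is projective over $\Spec R$, so $A$ is finite.
Property (L) is Remark \ref{rmk:literature}(iii).

Let $t \geq \dim \sT$.  The scheme $U$ is smooth and quasi-projective,
so Proposition \ref{pro:slow} provides a classical generator $B$ of
$\sD$ with $\sD \neq \gen{B}{t^2}$.  Replacing $B$ by $B \oplus \Sigma
B$ does not change the classes $\gen{B}{n}$, so by Remark
\ref{rmk:literature}(ii) we can assume that $B$ is in $F\sP$.
Proposition \ref{pro:intermediate} with $u = t^2$ shows that $t$ is in
$\OSpec \sT$.  No smaller integer than $\dim \sT$ is in the spectrum,
by definition.
\end{proof}

\begin{Theorem}
\label{thm:normal}
Let $X$ be a normal projective variety over $k$.  If $X$ is an
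elliptic curve, suppose that $k$ has characteristic zero.  Then
\[
  \OSpec X
  = \left\{
      \begin{array}{ll}
        \{ 0 \}       & \mbox{if $X$ is a point,} \\
        \{ 1,2 \}     & \mbox{if $X \cong \BP^1$,} \\
        \{ 1,2,3,4 \} & \mbox{if $X$ is an elliptic curve,} \\
        \{ r, r+1, r+2, \ldots \} & \mbox{otherwise,}
      \end{array}
    \right.
\]
where $r = \dim \Db(\coh X)$.  In each case it is an interval.
\end{Theorem}

\begin{proof}
The first case is clear, the second is \cite[prop.\ 15]{Orlov}, and
the third is \cite[thm.\ 1.22]{BFK}.  Any other normal projective
curve is smooth of genus at least $2$, so Theorem \ref{thm:relative}
applies with $R = k$.

Suppose that $d = \dim X \geq 2$ and let $D$ be a very ample divisor.
The singular locus has codimension at least $2$.  By the theorems of
Bertini, $d-1$ general members of $|lD|$ meet in a smooth connected
curve which is contained in the smooth locus.  Its genus $g$ satisfies
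\[
  2g - 2 = l^{d-1} \big( K_X \cdot D^{d-1} + (d-1) \, l \, D^d \big)
\]
by adjunction, and this is positive for large $l$.  So Theorem
\ref{thm:relative} applies again.
\end{proof}

\section{The Orlov spectrum of a triangulated category}
\label{sec:abstract}

Theorem C is the case of the following result in which $R$ is a field.

\begin{Theorem}
\label{thm:abstract}
In Setup \ref{set:scalars}, suppose that $\Hom^*(Y,Y')$ is finitely
generated over $R$ for all objects $Y$ and $Y'$.  If $u$ is in $\OSpec
\sT$, then so is each integer $t$ with $\dim \sT \leq t \leq
\sqrt{u}$.  Consequently, $\OSpec \sT$ is either finite or consists of
all integers $t \geq \dim \sT$.
\end{Theorem}

\begin{proof}
We can assume that $\sT$ is non-zero.  Let $B$ have generation time
$u$, so $B$ is a strong generator and $\sT \neq \gen{B}{u}$.  Every
object is finite, so Setup \ref{set:functor} is satisfied with $\sP =
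\sD = \sT$ and $F$ the identity.  Now apply Proposition
\ref{pro:intermediate}.  If the spectrum is infinite, then $u$ can be
taken arbitrarily large.
\end{proof}

\begin{Example}
\label{exa:sharp}
The condition $t^2 \leq u$ in Theorem \ref{thm:abstract} cannot be
relaxed to $t^2 \leq u+1$.

Let $k$ be algebraically closed of characteristic zero, let $t \geq
2$, and let $\sT$ be the singularity category of type $A_{2t^2-1}$.
It is a category of matrix factorisations with finite dimensional
morphism spaces and $\Sigma^2 = \operatorname{id}$.  So the theorem
applies, with $R$ the ring of Laurent polynomials in a variable of
degree $2$.  By \cite[thm.\ 1.9]{BFK},
\[
  \OSpec \sT = \{\, \lceil t^2/s \rceil - 1 \,|\, s \geq 1 \,\}.
\]
This set contains $0$ and $u = t^2-1$.  It does not contain $t$, since
$s = t$ gives $t-1$ while $s = t-1$ gives $t+1$.
\end{Example}

\section{Questions}
\label{sec:questions}

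We close with some problems which our method does not reach.

(1)  Is $\OSpec X$ an interval when $X$ is a smooth affine variety?
Theorem \ref{thm:abstract} applies, but if the spectrum is finite then
it says nothing above the square root of the maximum.

(2)  Does Theorem B hold for each quasi-projective scheme whose smooth
locus contains a smooth projective curve of genus at least $2$?
Proposition \ref{pro:slow} is available in this generality, but
perfect complexes need no longer be finite.

(3)  Can the spectrum of a projective scheme have a gap if the scheme
is not normal?  The schemes $\Spec k[x]/(x^n)$ are natural test cases
in view of Example \ref{exa:sharp}.

(4)  By Theorem A, the conjecture \cite[conj.\ 1.12]{BFK} predicts
that no admissible subcategory of the derived category of a smooth
projective variety has a gap.  Theorem C confirms this when the
spectrum of the subcategory is infinite.  Is it true when the spectrum
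is finite?

\end{document}
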